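\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{The Initial Value Problem for Quasilinear Singular SPDEs\\ beyond Subcriticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

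\begin{document}
\maketitle

\begin{abstract}
We give a renormalised solution theory for quasilinear generalised KPZ equations that are not subcritical. The noise need not belong to any space $C^{\alpha-2}$ with $\alpha>0$; it only has to be better than scaling-critical by a power of a logarithm. This covers space-time white noise in two dimensions and spatial white noise in four dimensions, each damped by a logarithmic Fourier multiplier. For analytic coefficients and initial data of any size, we show that a local counterterm makes the regularised solutions converge, globally in time and at fixed coupling. The limit is independent of the mollifier, depends continuously on the data, and is modelled after the solutions of the frozen-coefficient linear equations. In this regime the perturbation series needs renormalisation at infinitely many orders, and we do not use it. Instead, a composition of random holomorphic maps conjugates the equation to one that classical parabolic theory can solve.
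\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we solve the quasilinear initial value problem
\begin{equation}\label{ivp}
\begin{aligned}
\partial_t u-a(u):\nabla^2u-g(u):\nabla u\otimes\nabla u&=b(u)+\sigma(u)\xi &&\text{in }(0,\infty)\times\T^d,\\
u&=u_0&&\text{on }\{0\}\times\T^d
\end{aligned}
\end{equation}
for noises of critical regularity. If $\xi$ has parabolic regularity $C^{\alpha-2}$, one expects $u\in C^\alpha$, and the products in \eqref{ivp} have no classical meaning for $\alpha<1$. The terms of the perturbation series that contain $k$ copies of $\xi$ have homogeneity $k\alpha-2$. In the \emph{subcritical} case $\alpha>0$, only finitely many of these numbers are negative. We treat $\alpha=0$, where all of them are. The main examples are
\begin{equation}\label{examples}
\begin{aligned}
\xi&=\log^{-13}(e+\Delta^2-\partial_t^2)\,W, && W\text{ white noise on }\R\times\T^2,\\
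\xi&=\log^{-13}(e-\Delta)\,W, && W\text{ white noise on }\T^4.
\end{aligned}
\end{equation}
Neither lies in $C^{\alpha-2}$ for any $\alpha>0$. After mollification at scale $\varepsilon$, power counting gives a divergence of size $\varepsilon^{-2}$, up to logarithms, at every even order.

For these examples our main result (Theorem \ref{thm:main} and Corollary \ref{cor:gauss}) reads as follows. Let $a,g,\sigma$ be analytic and $a$ uniformly elliptic. There are deterministic functions $h_\varepsilon$ such that the solutions of \eqref{ivp}, with $\sigma(u)\xi$ replaced by $\sigma(u)\xi_\varepsilon-h_\varepsilon(u)$, converge uniformly on every bounded time interval, in probability. Neither the noise, the initial condition nor the oscillation of $a$ has to be small.

Subcriticality is the standing hypothesis of regularity structures \cite{H}, paracontrolled calculus \cite{GIP} and the renormalisation group approach of \cite{Ku,Du,CF}. For quasilinear equations, the range $\alpha>\frac23$ was treated by Otto and Weber \cite{OW} and in \cite{BDH,FG}. Our starting point is the work of Raithel and Sauer \cite{RS}, who solve \eqref{ivp} in this range for $g=0$, $\sigma=1$, $b(u)=-u$ and small data, by adding an initial layer to the periodic solution of \cite{OW}. Rougher subcritical noises are covered by the local theories of \cite{GH,BHK,BGN} and by the estimates of \cite{OSSW,LOTT}. Sauer and Steele \cite{SS} recently proved global existence for the semilinear subcritical equation on the circle.

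Much less is known at $\alpha=0$. If $a$ is constant, $g=0$ and the noise is white in time, then It\^o calculus applies under Dalang's condition \cite{Da}. Most other results concern weak coupling, where the amplitude of the noise vanishes as the regularisation is removed. See \cite{DG,CSZ} for the two-dimensional stochastic heat equation, and \cite{GR,DS} for the linear four-dimensional Anderson model, where diagrams of all orders are renormalised to obtain Gaussian fluctuations. The preprint \cite{Phi} uses the flow approach for a multicomponent $\Phi^4_4$ model, and \cite{CHZ} treats SDEs with logarithmically critical drifts. We know of no earlier solution theory for \eqref{ivp} at fixed coupling, even with constant $a$, in a regime that needs renormalisation at infinitely many orders.

\paragraph{Our approach: removing one scale at a time.}
Suppose that a change of unknown has removed all oscillations below the scale $\ell_n=2^{-n}$. A frozen-coefficient corrector, in the spirit of \cite{OW}, removes the next scale. It leaves an error $V_n(\phi)$, which is a local holomorphic functional of the new unknown $\phi$, of size $\ell_n^{-2}$ times a negative power of $n$. We never expand $V_n$ in the noise. We expand it to first order in $\phi$, and look at it from a larger scale $\ell$.
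\begin{itemize}[leftmargin=.25in]
\item The Taylor remainder gains a factor $(\ell_n/\ell)^2$.
\item The two Taylor coefficients are stationary fields with a finite range of dependence. The mean of the first goes into the counterterm, and the mean of the second vanishes by reflection symmetry. By independence, averaging then gains at least $(\ell_n/\ell)^2$.
\item Stationarity fails in an initial layer of thickness $\ell_n^2$, whose volume fraction is $(\ell_n/\ell)^2$.
\end{itemize}
Each gain turns $\ell_n^{-2}$ into $\ell^{-2}$, and the logarithm in the noise makes the sum over $n$ converge. Each step also loses derivatives in the variable $u$. As in KAM theory, we pay for this by shrinking a strip of analyticity by a summable amount.

Analytic effective equations on successive scales were introduced for SPDEs by Kupiainen \cite{Ku}, and an induction on scales based on independence goes back at least to \cite{BK}. The form $h(u)$ of the counterterm under reflection symmetry is that of \cite{OSSW,LOTT}. Our $L^\infty$-bound uses barriers started from constants. This idea is from \cite{SS} and from the work on the parabolic Anderson model that \cite{SS} adapts.

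\subsection{Notation}

For $z=(t,x)\in\R^{1+d}$ let $|z|=\max(|t|^{1/2},|x_1|,\dots,|x_d|)$. The open balls are $B_r(z)$, and $B_r=B_r(0)$. Functions on $\R\times\T^d$ are identified with functions on $\R^{1+d}$ that are periodic in $x$. Throughout,
\[
D=d+2,\qquad p=2D,\qquad \ell_n=2^{-n},\qquad q_n=pn,
\]
\[
\cN(\phi)=\partial_t\phi-a(\phi):\nabla^2\phi-g(\phi):\nabla\phi\otimes\nabla\phi,\qquad L^c=\partial_t-a(c):\nabla^2 .
\]
Constants in $\lesssim$, and the meaning of ``$n$ large'', depend only on $d,a,g,\sigma$ unless we say otherwise. The probability space is $\Omega$.

\section{Set-up and outline of the argument}

We work under the following assumptions.
\begin{itemize}[leftmargin=.5in]
\item[\textbf{(A1)}] The functions $a,g:\R\to\R^{d\times d}_{\rm sym}$ and $\sigma:\R\to\R$ have bounded holomorphic extensions to a strip $|\operatorname{Im}c|<2\eta$, and $a$ is uniformly positive definite on $\R$.
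\item[\textbf{(A2)}] The function $b$ is Lipschitz, and $b(c)\operatorname{sgn}c\le\bar b$ for some $\bar b\ge|b(0)|$.
\item[\textbf{(A3)}] Either $W$ is a white noise on $\R\times\T^d$ with $d\ge2$, and we put $D_*=d+2$; or $W$ is a white noise on $\T^d$ with $d\ge4$, and we put $D_*=d$.
\end{itemize}
Thus $D_*\ge4$. After decreasing $\eta$, we may assume that $\operatorname{Re}a$ is uniformly positive definite on the strip.

\subsection{Definitions and tools}

\textit{Norms:} We use the scaled, uniformly local norms
\begin{gather*}
\|f\|_{n,z}=\ell_n^{2-D/p}\|f\|_{L^p(B_{\ell_n}(z))},\qquad \|f\|_n=\sup_z\|f\|_{n,z},\\
[\phi]_n=\ell_n\|\nabla\phi\|_\infty+\|\partial_t\phi\|_n+\|\nabla^2\phi\|_n,\qquad \|\phi\|_{(n)}=\|\phi\|_\infty+[\phi]_n .
\end{gather*}
Let $\cW$ be the Banach space of all $\phi:\R^{1+d}\to\C$ with $\|\phi\|_{(0)}<\infty$. For $k\ge0$,
\begin{equation}\label{scales}
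\|f\|_{n+k}\le2^{-k}\|f\|_n,\qquad[\phi]_{n+k}\le2^{-k}[\phi]_n,\qquad\|f\|_{n-k}\lesssim4^k\|f\|_n .
\end{equation}
On $B=B_\ell(z_0)$, Morrey's inequality for $r=\phi-\phi(z_0)-\nabla\phi(z_0)\cdot(x-x_0)$ reads
\begin{equation}\label{morrey}
\|r\|_{L^\infty(B)}+\ell\|\nabla r\|_{L^\infty(B)}\lesssim\ell^{2-D/p}\big\||\partial_t\phi|+|\nabla^2\phi|\big\|_{L^p(B)} .
\end{equation}
In particular, the oscillation of $\phi$ on a ball of radius $\ell_n$ is $\lesssim[\phi]_n$.

\medskip\noindent\textit{Complex domains:} For real $s\ge2$ let
\[
\Sigma_s=\{c\in\C:\ |\operatorname{Re}c|<8^s,\ |\operatorname{Im}c|<\eta(1-1/s)\}.
\]
The distance from $\Sigma_s$ to $\partial\Sigma_{s+1/4}$ is $\gtrsim s^{-2}$. We need the open convex sets
\begin{align*}
\cD_n&=\{\phi\in\cW:\ \overline{\phi(\R^{1+d})}\subset\Sigma_{n-1/2},\ [\phi]_n<n^{-4}\},\\
\cD_n^+&=\{\phi\in\cW:\ \overline{\phi(\R^{1+d})}\subset\Sigma_{n-1/4},\ [\phi]_n<\tfrac32n^{-4}\}.
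\end{align*}
By \eqref{scales}, for large $n$,
\begin{equation}\label{nest}
\cD_n+\{\|\psi\|_{(n)}<\tfrac12n^{-4}\}\subset\cD_n^+\subset\cD_{n+1}.
\end{equation}

Let $|s-n|\le2$ and let $f:\Sigma_{s+1/4}\to L^p_{\rm loc}$ be holomorphic. Let $\phi$ take values in $\Sigma_s$ and have oscillation $\lesssim n^{-4}$ on $B_{\ell_n}(z)$. On this ball,
\[
f(\phi,\cdot)=\frac1{2\pi i}\oint\frac{f(c,\cdot)}{c-\phi}\,\dd c ,
\]
where the contour is a circle of radius $\sim n^{-2}$ around $\phi(z)$. This formula shows that the substitution is holomorphic in $(f,\phi)$, that it obeys the chain rule, and that
\begin{equation}\label{subst}
\|(\partial_c^jf)(\phi,\cdot)\|_{n,z}\lesssim n^{2j}\sup_c\|f(c)\|_{n,z}\qquad(j=0,1,2).
\end{equation}
The same bound holds in $L^\infty(B_{\ell_n}(z))$.

\begin{definition}[Symbols]
A symbol is a holomorphic map $Y=(Y^0,Y^1)$ from some $\Sigma_s$ to $L^p_{\rm loc}(\R^{1+d};\C\times\C^d)$. We put
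\begin{gather*}
Y[\phi]=Y^0(\phi,\cdot)+Y^1(\phi,\cdot)\cdot\nabla\phi,\\
|Y|_{n,z}=\sup_{c\in\Sigma_s}\big(\|Y^0(c)\|_{n,z}+n^{-4}\ell_n^{-1}\|Y^1(c)\|_{n,z}\big),\qquad|Y|_n=\sup_z|Y|_{n,z}.
\end{gather*}
A symbol is scalar if $Y^1=0$.
\end{definition}

A map has \emph{range} $r$ if, for each open set $U$, its output on $U$ is determined by its input on $U+B_r$. It is moreover \emph{causal} if $B_r$ can be replaced by $B_r^-=B_r\cap\{t\le0\}$. When the input is a spatial white noise, we project $U+B_r$ to $\T^d$.

\medskip\noindent\textit{Kernels:} Fix a real smooth cut-off that is even in $x$, supported in $B_1$ and equal to $1$ on $B_{1/2}$. For $|\operatorname{Im}c|\le\eta$, let $K_n^c$ be the heat kernel of $L^c$ times this cut-off, rescaled to $B_{\ell_n}$. Then
\[
L^cK_n^c=\delta-P_n^c ,
\]
where $P^c_n$ is smooth, has integral one, and is supported in $B_{\ell_n}\cap\{t\ge0\}$. Let $P^c_{n,m}=P^c_{n+1}*\dots*P^c_m$ and $P^c_{n,n}=\delta$. These kernels act on symbols at fixed $c$, for instance $(P_nY)(c)=P_n^c*Y(c)$. We also use the real mollifier $\varrho_n=P_n^c|_{c=0}$.

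The next two lemmas are classical; proofs are given in Appendix \ref{app}.

\begin{lemma}[Frozen kernels]\label{lem:kernel}
Uniformly in $c$, we have $\|K_n^c*f\|_{(n)}+\|P_n^c*f\|_n\lesssim\|f\|_n$, and $|P^c_{n,m}|\lesssim\ell_n^{-D}\one_{B_{\ell_n}}$ for $m>n$.
\end{lemma}

\begin{lemma}[Real solutions]\label{lem:classical}\
\begin{itemize}[leftmargin=.25in]
\item[i)] Let $u,v\in W^{2,1}_p((t_0,t_1)\times\T^d)$ be real, with $\cN(u)-F(u,\cdot)\le\cN(v)-F(v,\cdot)$. Assume that $|F(c,z)-F(c',z)|\le k(z)|c-c'|$ with $k\in L^p$. If $u\le v$ at time $t_0$, then $u\le v$.
\item[ii)] Let $\phi\in\cW$ be real and even in time about $t_1$. If $|\phi|\le M$ and $\|\one_{t<t_1}\cN(\phi)\|_j\le1$, then $[\phi]_j\le C(M)$, where $C(M)$ does not depend on $j$.
\end{itemize}
\end{lemma}

\subsection{The change of unknown}

This subsection is deterministic. Let $V:\cD_m\to L^p_{\rm loc}$ be holomorphic and of finite range. Its \emph{jet} is the symbol $X$ on $\Sigma_{m-3/4}$ given by
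\[
X^0(c)=V(c),\qquad X^1_i(c)=\dd V(c)[x_i]-x_i\,\dd V(c)[1].
\]
Here $c$ is regarded as a constant function. The term $\dd V(c)[x_i]$ makes sense because the range is finite, and $X^1$ does not depend on the origin of the coordinates.

\begin{lemma}[Taylor lemma]\label{lem:taylor}
Let $m$ be large, and let $V$ have range $2\ell_m$ and satisfy $\|V\|_m\le\beta$ on $\cD_m$. Then $|X|_m\lesssim\beta$. Moreover, for all large $n<m$ and $\phi\in\cD_n^+$,
\[
\|V(\phi)-X[\phi]\|_n\lesssim\beta\,(m/n)^8 .
\]
\end{lemma}

Without subtracting the jet, one would lose the factor $4^{m-n}$ from \eqref{scales}.

Fix a large integer $n_0$. By \emph{admissible data} we mean symbols $Y_n$ and scalar symbols $S_n$ on $\Sigma_n$, for $n\ge n_0$, that vanish for $n$ larger than some $N$ and satisfy
\[
|Y_n|_n,\ |S_n|_n\le2n^{-10}.
\]
One should think of $S_n$ as the forcing that enters at scale $\ell_n$, and of $Y_n$ as all the forcing that has accumulated up to that scale. With $\chi_n=K_nY_n$, we define by downward recursion in $n$
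\begin{align}
\zeta_n(\phi)&=\chi_n^0(\phi,\cdot)+\chi_n^1(\phi,\cdot)\cdot(\varrho_n*\nabla\phi),\notag\\
\Phi_n\phi&=\phi+\zeta_n(\phi),\qquad R_n=\Phi_N\circ\dots\circ\Phi_{n+1},\notag\\
G_n(\phi)&=(Y_n-S_n)[\phi]+\sum_{m>n}\big(V_m(\phi)-X_m[\phi]\big),\label{defG}\\
V_n(\phi)&=\cN(\phi)-\cN(\Phi_n\phi)+(Y_n-P_nY_n)[\phi]\notag\\
&\qquad+G_n(\Phi_n\phi)-G_n(\phi)+S_n[R_{n-1}\phi]-S_n[\phi],\label{defV}
\end{align}
where $X_n$ is the jet of $V_n$. For $n>N$ we have $R_n=\mathrm{id}$ and $G_n=V_n=0$.

\begin{theorem}[Normal form]\label{thm:nf}
If $n_0$ is large, the following holds for all admissible data and $n\ge n_0$, with constants independent of $N$ and $n_0$.
\begin{itemize}[leftmargin=.25in]
\item[i)] (Construction) The maps $\Phi_n,V_n$ are holomorphic on $\cD_n$, the maps $R_n,G_n$ are holomorphic on $\cD_n^+$, and $\Phi_n\cD_n\subset\cD_n^+$. They are causal with range $2\ell_n$, jointly in $\phi$ and $(Y_m,S_m)_{m\ge n}$. Moreover,
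\begin{equation}\label{nfbounds}
\|\zeta_n(\phi)\|_{(n)}\lesssim|Y_n|_n,\qquad\|R_n\phi-\phi\|_\infty+\|G_n(\phi)\|_n\lesssim n^{-9},\qquad|X_n|_n\lesssim n^{-12}.
\end{equation}
\item[ii)] (Conjugation) Suppose that, on an open set $U$,
\begin{equation}\label{consistent}
Y_m=P_{m+1}Y_{m+1}+X_{m+1}+S_m\qquad\text{for all }m\ge n .
\end{equation}
Then, for all $\phi\in\cD_n^+$,
\begin{equation}\label{conj}
\cN(R_n\phi)-\sum_{m>n}S_m[R_n\phi]=\cN(\phi)-G_n(\phi)\qquad\text{on }U .
\end{equation}
\item[iii)] (Stability) Consider two sets of data whose norms at scale $m$ are at most $m^{-10}$. For an open set $U$ let $U^*=U+B^-_{2\ell_n}$ and
\[
\delta=\sup_{m\ge n}m^{10}\big(|\one_{U^*}(Y_m-Y_m')|_m+|\one_{U^*}(S_m-S_m')|_m\big).
\]
Then, uniformly in $\phi\in\cD_n^+$,
\[
|\one_U(X_n-X_n')|_n\lesssim n^{-12}\delta,\qquad\|\one_U(G_n-G_n')(\phi)\|_n+\|\one_U(R_n\phi-R'_n\phi)\|_\infty\lesssim\delta .
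\]
If the primed data vanish, then also $\sup_c\|\one_UX_n^0(c)\|_n\lesssim n^{-12}\delta^2$.
\end{itemize}
\end{theorem}

\subsection{The noise and the ``offline'' data}

\begin{definition}[Noises]\label{def:noise}
A noise is a sequence $\xi=(\xi_n)_{n\ge1}$ of real, centred, jointly measurable random fields on $\R\times\T^d$ such that
\begin{itemize}[leftmargin=.3in]
\item[i)] the law of the sequence is invariant under space-time translations and under $x\mapsto-x$;
\item[ii)] for $n\ge2$, the field $\xi_n$ is a measurable function of $W$ of range $\ell_n$;
\item[iii)] $n^{12}\ell_n^2\|\xi_n(0)\|_{L^{q_n}(\Omega)}\to0$ as $n\to\infty$.
\end{itemize}
The distance between two noises is
\[
\tn{\xi-\xi'}=\sup_{n,z}\,n^{12}\ell_n^2\|\xi_n(z)-\xi'_n(z)\|_{L^{q_n}(\Omega)} .
\]
A noise is regular if only finitely many $\xi_n$ are non-zero.
\end{definition}

Regular noises are dense, and noises need not be Gaussian. We also write $\xi$ for the sum $\sum_n\xi_n$, which converges as a distribution by the proof of Lemma \ref{lem:avg} below. Subcriticality would correspond to a bound $\ell_n^2|\xi_n|\lesssim2^{-\alpha n}$ in place of iii).

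We now choose the data so that \eqref{consistent} holds except on rare events. On those events we truncate. For a symbol $Y$ on $\Sigma_n$ let
\[
(\cC_nY)(c,z)=\min\Big(1,\frac{n^{-10}}{\mu(z)}\Big)Y(c,z),\qquad\mu(z)=\sup_{z'\in B_{\ell_n}(z)}|Y|_{n,z'} .
\]
The prefactor does not depend on $c$, so $\cC_nY$ is again a symbol. On $B_{\ell_n}(z)$ we have $\mu\ge|Y|_{n,z}$. The prefactors of two symbols differ by at most $|\mu-\mu'|/\max(\mu,\mu')$. Hence
\begin{equation}\label{trunc}
|\cC_nY|_n\le n^{-10},\qquad|\cC_nY-\cC_nY'|_{n,z}\le2\sup_{z'\in B_{2\ell_n}(z)}|Y-Y'|_{n,z'} .
\end{equation}

An \emph{input} consists of a regular noise $\xi$, a starting time $s\in[-\infty,\infty)$, and finitely many bounded, real, periodic, deterministic functions $f_n$, $n\ge n_0$, supported in $\{s-\ell_n^2\le t\le s\}$. The $f_n$ will carry the initial condition. The input is \emph{stationary} if $s=-\infty$, in which case $f_n=0$. Starting from zero for large $n$, we define for $n\ge n_0$
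\begin{equation}\label{recursion}
\begin{aligned}
\tilde S_n(c)&=\one_{t>s}\big(\sigma(c)\xi_n-h_n(c)\big)+f_n,&\qquad S_n&=\cC_n\tilde S_n,\\
\tilde Y_n&=P_{n+1}\tilde Y_{n+1}+X_{n+1}+\tilde S_n,& Y_n&=\cC_n\tilde Y_n .
\end{aligned}
\end{equation}
Here
\[
h_n(c)=\E X^0_{n+1}(c,\cdot)
\]
is always computed from the stationary input with the same noise, so that it is constant in space-time. The recursion is explicit, because $X_{n+1}$ involves only data of index larger than $n$. The symbols $\tilde S_n$ and $\tilde Y_n$ are holomorphic on $\Sigma_{n+1/4}$; in norms and in $\cC_n$ we restrict them to $\Sigma_n$. All objects are periodic, and they are real for real $c$ and $\phi$.

Fix $\theta\in C_c^\infty(-1,1)$ with $\theta=1$ on $[-\frac12,\frac12]$, and let $\theta_n=\theta(8^{-n}\cdot)$. The \emph{counterterm} is
\begin{equation}\label{counter}
h^\xi=\sum_{n\ge n_0}\theta_nh_n\in C^\infty_c(\R).
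\end{equation}
It depends only on $a,g,\sigma$ and the law of $(\xi_n)_n$, and it vanishes for $\xi=0$.

For a random symbol we write $\langle Y\rangle_n=\sup_z\big\||Y|_{n,z}\big\|_{L^{q_n}(\Omega)}$.

\begin{proposition}[Stochastic estimates]\label{prop:stoch}
Let $n_0$ be large. For two inputs with the same starting time put
\[
\fd=\tn{\xi-\xi'}+\sup_nn^{12}\ell_n^2\|f_n-f_n'\|_\infty .
\]
Then, for all $n\ge n_0$,
\[
\langle\tilde Y_n-\tilde Y_n'\rangle_n+\langle\tilde S_n-\tilde S'_n\rangle_n\lesssim\fd\,n^{-21/2},\qquad\ell_n^2\sup_{\Sigma_{n+1/4}}|h_n-h'_n|\lesssim\fd\,n^{-12}.
\]
\end{proposition}

Taking the primed input to be zero gives bounds for a single input. Note that $n_0$ does not depend on the size of the noise.

\subsection{Statement and discussion of the main results}

Let $C^{\log}$ be the closure of $C^2(\T^d)$ under
\[
\|u_0\|_{\log}=\|u_0\|_\infty+\sup_{x\ne y}|u_0(x)-u_0(y)|\log^{12}\big(2+|x-y|^{-1}\big).
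\]
This space contains $C^\alpha(\T^d)$ for every $\alpha>0$. For a regular noise and $u_0\in C^2(\T^d)$, the renormalised problem is
\begin{equation}\label{ren}
\cN(u)=b(u)+\sigma(u)\xi-h^\xi(u)\quad\text{in }(0,\infty)\times\T^d,\qquad u(0)=u_0 .
\end{equation}
To describe the solution on small scales we use
\begin{equation}\label{defv}
v(c)=\sum_{m\ge1}K_m^c*Z_m(c),\qquad Z_m(c)=\sum_{k\ge m}P^c_{m,k}*\xi_k .
\end{equation}
By telescoping, $L^cv(c)=\xi-\sum_kP^c_{0,k}*\xi_k$. Thus $v(c)$ is a stationary solution of the frozen linear equation, up to a smooth remainder.

\begin{theorem}[The quasilinear problem]\label{thm:main}
Assume \textbf{(A1)}--\textbf{(A3)} and let $T<\infty$.
\begin{itemize}[leftmargin=.25in]
\item[i)] (Construction and stability) For each regular noise and $u_0\in C^2(\T^d)$, problem \eqref{ren} almost surely has a unique solution in $W^{2,1}_p((0,T)\times\T^d)$. The map
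\[
(\xi,u_0)\mapsto u\in C([0,T]\times\T^d)
\]
is uniformly continuous in probability on bounded sets for $\tn{\cdot}+\|\cdot\|_{\log}$. It therefore has a unique continuous extension to all noises and all $u_0\in C^{\log}$. Almost surely, $u$ has modulus of continuity $O(|\log r|^{-9})$.
\item[ii)] (Modelledness) Suppose that $\ell_n^2\|\xi_n(0)\|_{L^{q_n}(\Omega)}=O(n^{-\gamma})$ for some $\gamma>12$, and let $\tau>0$. There is an almost surely finite $C$ such that
\[
\big|u(z')-u(z)-\sigma(c)\big(v(c,z')-v(c,z)\big)\big|\le C\,\big|\log|z-z'|\big|^{14-2\gamma},\qquad c=u(z),
\]
whenever $\tau\le t,t'\le T$ and $|z-z'|\le\frac12$.
\end{itemize}
\end{theorem}

In the next statement, kernels are functions of $x$ alone if $W$ is a spatial white noise.

\begin{corollary}[Gaussian noise]\label{cor:gauss}
Let $\cK$ be real, even in $x$, bounded and rapidly decaying away from the origin, with
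\[
|\cK(z)|\le C|z|^{-2-D_*/2}\big|\log|z|\big|^{-14}\qquad\text{for }|z|\le\tfrac12 ,
\]
and let $\xi=\cK*W$. Both noises in \eqref{examples} are of this form. Let $\rho$ be bounded, even in $x$, supported in $B_1$ and of integral one, and let $\rho_\varepsilon$ be its rescaling to $B_\varepsilon$.

Then there are deterministic $h_\varepsilon\in C_c^\infty(\R)$ with the following property. If $u_0^\varepsilon\in C^2$ converges to $u_0$ in $C^{\log}$, then the solutions of
\[
\cN(u_\varepsilon)=b(u_\varepsilon)+\sigma(u_\varepsilon)\,\rho_\varepsilon*\xi-h_\varepsilon(u_\varepsilon),\qquad u_\varepsilon(0)=u_0^\varepsilon,
\]
converge in probability in $C([0,T]\times\T^d)$ for every $T$. The limit does not depend on $\rho$, and it satisfies part ii) of Theorem \ref{thm:main} with $14-2\gamma=-13$.
\end{corollary}

For \eqref{examples}, the increments of $v(c)$ at distance $r$ have standard deviation of order $|\log r|^{-25/2}$. The error in part ii) is therefore of lower order. Also, by part i), $u$ tends to the solution of $\cN(u)=b(u)$ as the amplitude of the noise tends to zero. So the renormalisation removes neither the noise nor the nonlinearity.

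\begin{remark}[On the assumptions]
Some logarithm is necessary. With $\log^{-\beta}$ in \eqref{examples}, already the linear equation has continuous solutions only for $\beta>1$. We do not expect the exponent $13$ to be optimal. The condition $D_*\ge4$ is the endpoint of the condition $\alpha>1-D_*/4$ that prevents variances from blowing up in the subcritical theory; see \cite{LOTT,GHs}. This is why the case $d=1$ of \cite{RS} is excluded. Analyticity and the locality in Definition \ref{def:noise} are restrictions of our method. In particular, we do not treat noise that is white in time but coloured in space.
\end{remark}

\section{Proof of Lemma \ref{lem:taylor} (\textit{Taylor lemma}): Passing to larger scales}

\begin{proof}
\textbf{Step 1:} \textit{(Bound for the jet)}\quad For $c\in\Sigma_{m-3/4}$, the $\|\cdot\|_{(m)}$-ball of radius $m^{-4}$ around $c$ lies in $\cD_m$. Cauchy's estimates give
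\begin{equation}\label{cauchy}
\begin{aligned}
\|\dd V(c)[\psi]\|_m&\le\beta m^4\|\psi\|_{(m)},\\
\|V(c+\psi)-V(c)-\dd V(c)[\psi]\|_m&\lesssim\beta m^8\|\psi\|_{(m)}^2\qquad\text{if }\|\psi\|_{(m)}\le\tfrac12m^{-4}.
\end{aligned}
\end{equation}
Fix $z_0$, and let $B=B_{\ell_m}(z_0)$ and $B^*=B_{4\ell_m}(z_0)$. Let $\vartheta$ be a cut-off for $B_{3\ell_m}(z_0)$ in $B^*$. On $B$,
\[
X^1_i(c)=\dd V(c)[\vartheta\,(x-x_0)_i]-(x-x_0)_i\,\dd V(c)[1].
\]
Hence $\|X^1(c)\|_{m,z_0}\lesssim\beta m^4\ell_m$, and $|X|_m\lesssim\beta$.

\medskip\noindent\textbf{Step 2:} \textit{(Estimate on one ball)}\quad Let $\phi\in\cD_n^+$. It belongs to $\cD_m$ and takes values in $\Sigma_{m-5/4}$. Write $\phi=c+l+r$ with $c=\phi(z_0)$ and $l=\nabla\phi(z_0)\cdot(x-x_0)$, and put
\[
\mu=\ell_m^{2-D/p}\big\||\partial_t\phi|+|\nabla^2\phi|\big\|_{L^p(B^*)},\qquad\nu=\ell_m\|\nabla\phi\|_\infty .
\]
Then $\mu,\nu\lesssim m^{-4}$. We have $\|\vartheta l\|_{(m)}\lesssim\nu$ and, by \eqref{morrey}, $\|\vartheta r\|_{(m)}\lesssim\mu$. We claim that
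\begin{equation}\label{oneball}
\|V(\phi)-X[\phi]\|_{m,z_0}\lesssim\beta\,(m^4\mu+m^8\nu^2).
\end{equation}
The left-hand side is $\lesssim\beta$ by Step 1 and \eqref{subst}, so we may assume that $m^4(\mu+\nu)$ is small. Then $V(\phi)=V(c+\vartheta l+\vartheta r)$ on $B$. By \eqref{cauchy}, and up to an error allowed in \eqref{oneball}, this equals
\[
V(c)+\dd V(c)[l]=X^0(c)+l\,\partial_cX^0(c)+X^1(c)\cdot\nabla\phi(z_0).
\]
By Taylor's formula, \eqref{morrey} and \eqref{subst}, the last expression differs from $X[\phi]$ by $\lesssim\beta(m^4\mu+m^6(\mu+\nu)^2)$. This proves \eqref{oneball}.

\medskip\noindent\textbf{Step 3:} \textit{(Summation)}\quad In unscaled form, \eqref{oneball} says that
\[
\|V(\phi)-X[\phi]\|_{L^p(B)}\lesssim\beta m^4\big\||\partial_t\phi|+|\nabla^2\phi|\big\|_{L^p(B^*)}+\beta m^8\|\nabla\phi\|_\infty^2|B|^{1/p}.
\]
Cover a ball of radius $\ell_n$ by such balls $B$, with bounded overlap, and sum the $p$-th powers. This gives
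\[
\|V(\phi)-X[\phi]\|_n\lesssim\beta\big(m^4[\phi]_n+m^8[\phi]_n^2\big)\lesssim\beta(m/n)^8.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:nf}: Analysis of the change of unknown}

\begin{proof}
We prove i) by downward induction, together with the bound $\|V_n\|_n\le C_1n^{-10}$ on $\cD_n$. The constant $C_1$ is fixed in Step 3. In Steps 1--3 we rescale so that $\ell_n=1$, and we take $\phi\in\cD_n$.

\medskip\noindent\textbf{Step 1:} \textit{(The corrector)}\quad Let $\pi=\varrho_n*\nabla\phi$. This function and each of its derivatives is $O(n^{-4})$. By Lemma \ref{lem:kernel}, the function $\chi(c)=\chi_n^0(c)+\chi_n^1(c)\cdot\pi$ satisfies $\|\chi(c)\|_{(n)}\lesssim|Y_n|_n$.

We have $\zeta:=\zeta_n(\phi)=\chi(\phi,\cdot)$. In the chain rule, each $\partial_c$ costs a factor $n^2$ by \eqref{subst} and comes with a derivative of $\phi$, which is $O(n^{-4})$. Hence
\[
\|\zeta\|_{(n)}\lesssim|Y_n|_n\lesssim n^{-10}.
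\]
By \eqref{nest}, $\Phi_n$ maps $\cD_n$ into $\cD_n^+\subset\cD_{n+1}$. So $R_{n-1}$ is defined on $\cD_n$, and
\[
\|R_{n-1}\phi-\phi\|_\infty\lesssim\sum_{m\ge n}m^{-10}\lesssim n^{-9}.
\]

\noindent\textbf{Step 2:} \textit{(The first line of \eqref{defV})}\quad The difference
\begin{align*}
&\cN(\phi)-\cN(\phi+\zeta)+(\partial_t-a(\phi):\nabla^2)\zeta\\
&\quad=\big(a(\phi+\zeta)-a(\phi)\big):\nabla^2(\phi+\zeta)+g(\phi+\zeta):\nabla(\phi+\zeta)^{\otimes2}-g(\phi):\nabla\phi^{\otimes2}
\end{align*}
is $O(n^{-14})$ in $\|\cdot\|_n$. Next, with every function of $c$ evaluated at $c=\phi$,
\[
(\partial_t-a(\phi):\nabla^2)\zeta=L^c\chi+\partial_c\chi\,L^c\phi-2\,\nabla\partial_c\chi\cdot a\nabla\phi-\partial_c^2\chi\,\nabla\phi\cdot a\nabla\phi .
\]
The last three terms are $O(n^{-12})$. Since $L^c\chi_n=Y_n-P_nY_n$, what remains of the first line of \eqref{defV} is
\begin{align*}
V^\flat_n(\phi)&:=(Y_n-P_nY_n)[\phi]-L^c\chi\\
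&\phantom{:}=(Y_n^1-P_nY_n^1)\cdot(\nabla\phi-\pi)-\sum_i\big(\chi^1_{n,i}\,L^c\pi_i-2\,\nabla\chi^1_{n,i}\cdot a\nabla\pi_i\big).
\end{align*}
We have $\|V_n^\flat\|_n\le C_2n^{-10}$, with $C_2$ independent of $C_1$. Moreover, $V^\flat_n(\phi)$ vanishes on $B_1(z)$ whenever $\nabla\phi$ is constant on $B_2(z)$. Therefore the jet of $V_n^\flat$ is zero.

\medskip\noindent\textbf{Step 3:} \textit{(The second line of \eqref{defV})}\quad By the induction hypothesis, \eqref{subst} and Lemma \ref{lem:taylor}, on $\cD_n^+$ we have
\[
\|G_n\|_n\lesssim n^{-10}+C_1\sum_{m>n}m^{-10}(m/n)^8\lesssim(1+C_1)\,n^{-9}.
\]
By \eqref{nest} and Cauchy's estimate,
\[
\|G_n(\phi+\zeta)-G_n(\phi)\|_n\lesssim(1+C_1)\,n^{-9}\,n^4\,n^{-10}=(1+C_1)\,n^{-15}.
\]
By \eqref{subst} and Step 1, $\|S_n[R_{n-1}\phi]-S_n[\phi]\|_n\lesssim n^2n^{-10}n^{-9}$.

Take $C_1=C_2+1$ and then $n_0$ large. We obtain $\|V_n-V_n^\flat\|_n\lesssim n^{-12}$ and $\|V_n\|_n\le C_1n^{-10}$.

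The map $\Phi_n$ is causal with range $\ell_n$, so $R_{n-1}$ is causal with range $2\ell_n$. By induction, $G_n$ is causal with range $2\ell_{n+1}=\ell_n$. Hence $V_n$ is causal with range $2\ell_n$. Lemma \ref{lem:taylor}, applied to $V_n-V_n^\flat$, now gives $|X_n|_n\lesssim n^{-12}$. All the maps are built from operations that are holomorphic jointly in $\phi$ and the data. This proves i).

\medskip\noindent\textbf{Step 4:} \textit{(Conjugation)}\quad The identity \eqref{conj} is trivial for $n>N$. Assume that it holds for $n$, that \eqref{consistent} holds for $m=n-1$, and let $\phi\in\cD^+_{n-1}$. On $U$, the definitions \eqref{defG} and \eqref{defV} give
\begin{align*}
G_{n-1}(\phi)&=G_n(\phi)-(Y_n-P_nY_n)[\phi]+S_n[\phi]+V_n(\phi)\\
&=\cN(\phi)-\big(\cN(\Phi_n\phi)-G_n(\Phi_n\phi)\big)+S_n[R_{n-1}\phi].
\end{align*}
Inserting \eqref{conj} for $\Phi_n\phi$ yields \eqref{conj} for $n-1$.

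\medskip\noindent\textbf{Step 5:} \textit{(Stability)}\quad If $\delta\ge\frac12$, the claims follow from \eqref{nfbounds}. Otherwise consider, for $m\ge n$,
\[
Y_m'+\lambda\one_{U^*}(Y_m-Y_m'),\qquad S_m'+\lambda\one_{U^*}(S_m-S_m').
\]
These data are admissible for complex $|\lambda|<1/\delta$. On $U$ they produce the primed objects for $\lambda=0$ and, by locality, the unprimed ones for $\lambda=1$. The Lipschitz bounds follow from \eqref{nfbounds} and the Schwarz lemma.

Now let the primed data vanish and let $\phi=c$ be constant. In Step 2, only the terms $(a(c+\zeta)-a(c)):\nabla^2\zeta$ and $g(c+\zeta):\nabla\zeta^{\otimes2}$ survive. The maps $\zeta$, $G_n$, $S_n$ and $R_{n-1}-\mathrm{id}$ all vanish at $\lambda=0$. So $X_n^0(c)=V_n(c)$ vanishes to second order at $\lambda=0$, and the Schwarz lemma gives the factor $\delta^2$.
\end{proof}

\section{Argument for Proposition \ref{prop:stoch}: Construction of the ``offline'' data}

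The only probabilistic cancellation in the paper is the following. It is also where $D_*\ge4$ enters.

\begin{lemma}[Averaging]\label{lem:avg}
Let $0\le n<m$ and $q\ge p$. Let $F$ be a periodic field that is a function of $W$ of range $5\ell_m$. Assume that $\E F=0$ outside a time interval of length $\lesssim\ell_m^2$. If $|P|\le\ell_n^{-D}\one_{B_{\ell_n}}$, then
\[
\sup_z\big\|\|P*F\|_{n,z}\big\|_{L^q(\Omega)}\lesssim\sqrt q\,A,\qquad A:=\sup_z\big\|\|F\|_{m,z}\big\|_{L^q(\Omega)}.
\]
\end{lemma}

\begin{proof}
Let $J=\ell_n/\ell_m$. Split the integral $P*F(z)$ into $\lesssim J^D$ integrals over parabolic boxes of side $\ell_m$. Each has $L^q(\Omega)$-norm $\lesssim J^{-D}\ell_m^{-2}A$. Only $\lesssim J^d$ of them have non-zero mean, so
\[
|\E\,P*F(z)|\lesssim J^{-2}\ell_m^{-2}A=\ell_n^{-2}A .
\]
If $W$ is spatial, merge the boxes that have the same projection to $\T^d$. In both cases we now have $\lesssim J^{D_*}$ terms of norm $\lesssim J^{-D_*}\ell_m^{-2}A$. They fall into boundedly many families of independent variables. The Marcinkiewicz--Zygmund inequality bounds the centred sum by
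\[
\sqrt q\,J^{-D_*/2}\ell_m^{-2}A\le\sqrt q\,\ell_n^{-2}A ,
\]
up to a constant. As $q\ge p$, Minkowski's inequality turns this pointwise bound into the claim.
\end{proof}

The choice $q_n=pn$ lets us take suprema at bounded cost. If random symbols $F_m$ satisfy $\langle F_m\rangle_m\le\Theta m^{-21/2}$ for $m\ge n$, and $U$ is bounded, then
\begin{equation}\label{max}
\Big\|\sup_{m\ge n}m^{10}\sup_{z\in U}|F_m|_{m,z}\Big\|_{L^{q_n}(\Omega)}\le C\,\Theta\,n^{-1/2},
\end{equation}
where $C$ depends only on $d$ and an upper bound for the diameter of $U$. Indeed, the supremum over $z$ is bounded by a constant times a maximum over $C2^{Dm}$ points. This costs a factor $(C2^{Dm})^{1/q_m}\le C$ in $L^{q_m}(\Omega)$. Then one uses $\sum_{m\ge n}m^{-q_n/2}\le2n^{-q_n/2}$.

\begin{proof}[Proof of Proposition \ref{prop:stoch}]
Let $\Theta$ be the maximum of
\[
n^{21/2}\big(\langle\tilde Y_n-\tilde Y_n'\rangle_n+\langle\tilde S_n-\tilde S_n'\rangle_n\big)
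\]
over $n\ge n_0$, taken both for the given pair of inputs and for the corresponding stationary pair. It is finite because the inputs have finitely many scales. We show that $\Theta\lesssim\fd+n_0^{-1/2}\Theta$.

\medskip\noindent\textbf{Step 1:} \textit{(The sources are local and centred)}\quad Let $F_m=X_{m+1}+\tilde S_m$, regarded as a symbol on $\Sigma_{m+1/4}$. By \eqref{recursion},
\begin{equation}\label{duhamel}
\tilde Y_n=\sum_{m\ge n}P_{n,m}F_m .
\end{equation}
By downward induction, as functions of $(\tilde S_k)_{k\ge n}$, the symbol $\tilde Y_n$ has range $4\ell_n$, the symbols $Y_n,S_n$ have range $6\ell_n$, and $X_n$ has range $8\ell_n$. Hence $F_m$ is a function of $W$ of range $5\ell_m$, and it coincides with its stationary version for $t>s+16\ell_m^2$. It vanishes for $t<s-\ell_m^2$, by causality and because $\cC_n$ does not enlarge supports.

For a stationary input, the construction commutes with translations. It also commutes with $x\mapsto-x$, under which the vector component of a symbol changes sign. So $\E F_m^1=0$, and $\E F_m^0=0$ by the choice of $h_m$. Thus Lemma \ref{lem:avg} applies to the components of $F_m(c)-F_m'(c)$.

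\medskip\noindent\textbf{Step 2:} \textit{(Size of the sources)}\quad Apply part iii) of Theorem \ref{thm:nf} with $U=B_{\ell_m}(z)$. By \eqref{trunc} and \eqref{max}, we have $\|\delta\|_{L^{q_m}(\Omega)}\lesssim\Theta m^{-1/2}$. Therefore
\[
\langle X_m-X_m'\rangle_m\lesssim\Theta\,m^{-25/2}.
\]
For the stationary pair, taking expectations gives
\begin{equation}\label{hbound}
\ell_m^2\sup_{\Sigma_{m+1/4}}|h_m-h_m'|\lesssim\Theta\,m^{-25/2}.
\end{equation}
Consequently, with suprema over $c\in\Sigma_{m+1/4}$,
\begin{equation}\label{sources}
\langle\tilde S_m-\tilde S_m'\rangle_m+\langle F_m-F_m'\rangle_m\lesssim\fd\,m^{-12}+\Theta\,m^{-25/2}.
\end{equation}

\noindent\textbf{Step 3:} \textit{(Averaging and absorption)}\quad Fix $z$. Let $y(c)$ be the quantity under the supremum in the definition of $|\tilde Y_n-\tilde Y'_n|_{n,z}$. The weight $n^{-4}\ell_n^{-1}$ increases with $n$ for $n\ge n_0$. So \eqref{duhamel}, \eqref{sources} and Lemmas \ref{lem:kernel} and \ref{lem:avg} give, for each fixed $c\in\Sigma_{n+1/4}$,
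\[
\|y(c)\|_{L^{q_n}(\Omega)}\lesssim\sqrt n\sum_{m\ge n}\big(\fd\,m^{-12}+\Theta\,m^{-25/2}\big)\lesssim\big(\fd+\Theta\,n^{-1/2}\big)n^{-21/2}.
\]
The function $y^{q_n}$ is subharmonic, so
\[
\sup_{\Sigma_n}y^{q_n}\lesssim n^4\int_{\Sigma_{n+1/4}}y^{q_n}.
\]
The supremum over $\Sigma_n$ thus costs a factor $(Cn^48^n)^{1/q_n}\lesssim1$. Together with \eqref{sources}, this gives $\Theta\lesssim\fd+n_0^{-1/2}\Theta$. For large $n_0$ we conclude that $\Theta\lesssim\fd$. The bound for $h_n$ follows from \eqref{hbound}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: Treatment of the quasilinear problem}

The conjugated equation will have the form $\cN(\phi)=H(\phi)$. Here $H$ is a causal map from the real periodic elements of $\cD_n$ to real periodic functions, and
\begin{equation}\label{H}
\|H(\phi)\|_n\lesssim n^{-9},\qquad\|H(\phi)-H(\psi)\|_n\lesssim n^{-5}\|\phi-\psi\|_{(n)}.
\end{equation}
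A function on $\{t\le t_1\}$ is identified with its even reflection about $t_1$. Restricting a function to $\{t\le t_1\}$ and reflecting it increases $[\cdot]_n$ by at most a factor $2$.

\begin{lemma}[Continuation]\label{lem:cont}
There is $\kappa>0$ such that the following holds for large $n$ and $H$ as in \eqref{H}. Let $\phi$ be a real periodic solution of $\cN(\phi)=H(\phi)$ on $\{t<t_1\}$ with
\begin{equation}\label{restart}
|\phi|\le8^{n-1},\qquad[\phi]_n\le\kappa n^{-4}.
\end{equation}
Then $\phi$ can be continued to a solution $\phi^+\in\cD_n$ on $\{t<t_1+\ell_n^2\}$, and $|\phi^+-\phi|\le n^{-4}$ on this set. For a second such pair $(\phi',H')$,
\[
\|\phi^+-\phi'^+\|_{(n)}\lesssim\|\phi-\phi'\|_{(n)}+\sup_\psi\|H(\psi)-H'(\psi)\|_n .
\]
\end{lemma}

\begin{proof}
Let $L=\partial_t-a(\phi):\nabla^2$. After rescaling to $\ell_n=1$, its coefficients have a fixed modulus of continuity. By maximal $L^p$-regularity \cite{Kr}, localised with exponential weights, the inverse of $L$ on $(t_1,t_1+\ell_n^2)$ with zero initial data is bounded from $\|\cdot\|_n$ to $\|\cdot\|_{(n)}$.

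We look for $\phi^+=\phi+w$ with $w=0$ for $t\le t_1$ and
\[
w=L^{-1}\big(H(\phi+w)-\cN(\phi+w)+Lw\big).
\]
On the ball $\|w\|_{(n)}\le\frac14n^{-4}$, the bracket has Lipschitz constant $\lesssim n^{-4}$. At $w=0$ its norm is $\lesssim\kappa n^{-4}+n^{-9}$. For small $\kappa$ and large $n$, the right-hand side is therefore a contraction of this ball, and $\phi^+\in\cD_n$. The contraction depends on $(\phi,H)$ with Lipschitz constant $\lesssim1$, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Steps 1--5 prove i), and Steps 6 and 7 prove ii). We may take $T\in\mathbb N$. Fix $\Lambda\ge1$ and $\epsilon>0$. Consider a regular noise and $u_0\in C^2$ with $\tn\xi,\|u_0\|_{\log}\le\Lambda$. Constants $C$ may depend on $\Lambda,T,\epsilon$ and the coefficients. Uniqueness for \eqref{ren} follows from part i) of Lemma \ref{lem:classical}.

\medskip\noindent\textbf{Step 1:} \textit{(The initial condition as a source)}\quad For $t\le0$ let $\bar u(t)=e^{\min(|t|,1)\Delta}u_0$, and put $f=\one_{t<0}\,\cN(\bar u)$. By the usual heat kernel bounds, $|f|\le C$ for $t<-1$ and
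\[
|f(t,x)|\le C|t|^{-1}\log^{-12}(2+|t|^{-1})\qquad\text{for }-1<t<0 .
\]
The same bounds hold for differences, with an additional factor $\|u_0-u_0'\|_{\log}$. Put
\[
f_m=f\one_{-\ell_m^2<t\le-\ell_{m+1}^2}\quad(n_0\le m<N),\qquad f_N=f\one_{t>-\ell_N^2}.
\]
Since $u_0\in C^2$, the function $f$ is bounded. We choose $N$ larger than all other scales in the argument, and so large that $N^{12}\ell_N^2\|f\|_\infty$ is as small as we please. Then $\sup_mm^{12}\ell_m^2\|f_m\|_\infty\le C$.

We use this input with $s=0$. We also use the inputs with $f=0$ and $s\in[0,T]$.

\medskip\noindent\textbf{Step 2:} \textit{(The conjugated equation)}\quad For one of these inputs, let $\cE_n$ be the event that
\[
|\tilde Y_m|_{m,z}+|\tilde S_m|_{m,z}\le m^{-10}\qquad\text{for all }m\ge n\text{ and all }z\text{ with }t<T+1 .
\]
These symbols are periodic and vanish for $t<-1$. So Proposition \ref{prop:stoch}, \eqref{max} and Chebyshev's inequality give
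\begin{equation}\label{bad}
\mathbb P(\cE_n^c)\le(Cn^{-1/2})^{pn}.
\end{equation}
Also by \eqref{max}, there is an event $\cE$ of probability at least $1-\epsilon$ on which $\|\one_{0<t<T}\xi_m\|_m\le Cm^{-10}$ for all $m\ge1$.

Let $\hat b$ be bounded and Lipschitz. For real periodic $\phi\in\cD_n$, put $u=R_n\phi$ and
\[
H(\phi)=\one_{t<T}\Big\{G_n(\phi)+f\one_{t\le-\ell_{n+1}^2}+\one_{t>s}\Big(\hat b(u)+\sigma(u)\sum_{m\le n}\xi_m-\sum_{n_0\le m\le n}(\theta_mh_m)(u)\Big)\Big\}.
\]
On $\cE$, the terms other than $G_n$ have norm at most $Cn^{-10}$ in $\|\cdot\|_n$, and the same bound holds for their Lipschitz constant in $u\in L^\infty$. This follows from \eqref{scales}, Step 1 and Proposition \ref{prop:stoch}, with $C$ depending also on $\hat b$. By \eqref{nest}, \eqref{nfbounds} and Cauchy's estimate, $G_n$ and $R_n-\mathrm{id}$ have Lipschitz constant $\lesssim n^{-5}$ on $\cD_n$, in $\|\cdot\|_n$ and $L^\infty$ respectively. Hence \eqref{H} holds on $\cE$ once $n\ge C$.

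On $\cE_n$, the truncations at scales $m\ge n$ are inactive for $t<T$, so \eqref{consistent} holds there. Moreover $\theta_m(u)=1$ for $m>n$. By \eqref{conj}, if $\cN(\phi)=H(\phi)$ for $t<t_1\le T$, then $u\in\cW$ solves
\begin{equation}\label{ueq}
\cN(u)=f+\one_{t>s}\big(\hat b(u)+\sigma(u)\xi-h^\xi(u)\big)\qquad\text{for }t<t_1 .
\end{equation}

\noindent\textbf{Step 3:} \textit{($L^\infty$-bound)}\quad Let $s_k=k\ell_{n_1}^2$ for $0\le k\le T4^{n_1}$, and consider the inputs with $s=s_k$ and $f=0$. By \eqref{bad}, we can fix $n_1$ so large that all their events $\cE_{n_1}$ hold simultaneously with probability at least $1-\epsilon$. We work on these events and on $\cE$.

Take $\hat b\equiv\pm\bar b$ and $c=\pm(\Lambda+1+k)$, where $s_k<T$. For large $n_1$ we have $|c|\le8^{n_1-1}$. The data vanish for $t<s_k$, so $\phi\equiv c$ solves $\cN(\phi)=H(\phi)$ there. Lemma \ref{lem:cont} and \eqref{nfbounds} give a solution of \eqref{ueq} on $(s_k,s_{k+1})$ that starts from $c$ and stays within distance $1$ of $c$. By \textbf{(A2)}, it is a supersolution of \eqref{ren} for the upper sign and a subsolution for the lower sign.

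By comparison and induction on $k$, every solution of \eqref{ren} on an interval $[0,t_1]\subset[0,T]$ satisfies
\[
|u|\le M:=\Lambda+1+T4^{n_1}.
\]
The same holds if $b$ is replaced by $\hat b(c)=b(\max(-M,\min(c,M)))$, which satisfies \textbf{(A2)} with the same $\bar b$. We use this $\hat b$ from now on.

\medskip\noindent\textbf{Step 4:} \textit{(Global solvability)}\quad We now use the input of Step 1. We choose $n$ large depending only on $M,\Lambda,T,\epsilon$ and the coefficients, with $\mathbb P(\cE_n)\ge1-\epsilon$, and we work on $\cE_n$ as well.

For $t<-1$ we have $G_n=0$ and $R_n=\mathrm{id}$. Thus $\phi=e^\Delta u_0$ solves $\cN(\phi)=H(\phi)$ there and satisfies \eqref{restart}. We claim that \eqref{restart} persists, so that Lemma \ref{lem:cont} can be iterated up to time $T$.

Let $\phi\in\cD_n$ be the solution up to a time $t_1\le T$. By \eqref{ueq} and uniqueness, $u=\bar u$ for $t\le\min(t_1,0)$. Step 3 gives $|u|\le M$, and so $|\phi|\le M+1\le8^{n-1}$. By \eqref{H} and \eqref{scales}, there is $k$ with $4^k\sim n^9$ such that $\|\one_{t<t_1}\cN(\phi)\|_{n-k}\le1$. Part ii) of Lemma \ref{lem:classical} and \eqref{scales} yield
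\[
[\phi]_n\le2^{-k}[\phi]_{n-k}\lesssim C(M+1)\,n^{-9/2}.
\]
This is less than $\kappa n^{-4}$ for large $n$, which proves the claim. So $u=R_n\phi$ solves \eqref{ren} on $[0,T]$ with probability at least $1-3\epsilon$. Since $\epsilon$ is arbitrary, a solution exists almost surely.

\medskip\noindent\textbf{Step 5:} \textit{(Stability and modulus of continuity)}\quad Let $(\xi',u_0')$ be a second pair with the same bound $\Lambda$, and let $\fd_0=\tn{\xi-\xi'}+\|u_0-u_0'\|_{\log}>0$. The scale $n$ in Step 4 is the same for both pairs. With a common large $N$ in Step 1, we have $\fd\le C\fd_0$.

We combine Proposition \ref{prop:stoch}, \eqref{trunc}, \eqref{max} and part iii) of Theorem \ref{thm:nf} with $U=\{t<T\}$. They give a random variable $\Xi$ with $\|\Xi\|_{L^p(\Omega)}\le C\fd_0$ such that, on the good events of both pairs,
\[
\sup_\psi\big(\|H(\psi)-H'(\psi)\|_n+\|\one_{t<T}(R_n\psi-R_n'\psi)\|_\infty\big)\le\Xi .
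\]
Applying Lemma \ref{lem:cont} at each of the $(T+1)4^n$ time steps gives $\|\phi-\phi'\|_{(n)}\le C\Xi$. Hence $|u-u'|\le C\Xi$ on $[0,T]\times\T^d$. For every $r>0$ we obtain
\[
\mathbb P\Big(\sup_{[0,T]\times\T^d}|u-u'|>r\Big)\le6\epsilon+C\fd_0/r ,
\]
which is the asserted uniform continuity.

For $m\ge n$ put $\phi_m=\Phi_m\circ\dots\circ\Phi_{n+1}\phi$, so that $u=R_m\phi_m$. By \eqref{scales} and \eqref{nfbounds},
\[
[\phi_m]_m\le\tfrac12[\phi_{m-1}]_{m-1}+Cm^{-10},\qquad\|u-\phi_m\|_\infty\lesssim m^{-9}.
\]
So the oscillation of $u$ on balls of radius $\ell_m$ is at most $Cm^{-9}$. This holds with probability at least $1-3\epsilon$, uniformly over regular noises and $C^2$ initial data bounded by $\Lambda$. It therefore passes to the extension.

\medskip\noindent\textbf{Step 6:} \textit{(The data are nearly linear in the noise)}\quad Approximate $\xi$ by its truncations to finitely many scales, and $u_0$ by $C^2$ functions. In this step and the next, $O(\cdot)$ denotes a bound that holds locally uniformly in $z$, with a random constant that is bounded in probability along the approximation.

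Consider the stationary input. The objects of index $m\ge k$ depend only on the noise $(\xi_j\one_{j\ge k})_j$, whose norm is at most $Ck^{12-\gamma}$. Proposition \ref{prop:stoch} for this noise gives $\langle\tilde Y_k\rangle_k\le Ck^{3/2-\gamma}$. By \eqref{trunc} and \eqref{max}, the quantity $\delta$ in part iii) of Theorem \ref{thm:nf}, at scale $k$ and with $U=B_{\ell_k}(z)$, has $L^{q_k}(\Omega)$-norm at most $Ck^{23/2-\gamma}$. The quadratic bound there yields
\[
\Big\|\sup_c\|X_k^0(c)\|_{k,z}\Big\|_{L^{q_k/2}(\Omega)}\le Ck^{11-2\gamma}.
\]
By \eqref{duhamel} and \eqref{defv},
\[
\tilde Y_m^0-\sigma Z_m=\sum_{k\ge m}P_{m,k}\big(X^0_{k+1}-\E X^0_{k+1}\big).
\]
Step 3 of the proof of Proposition \ref{prop:stoch}, with exponent $q_m/2$, bounds this difference by $Cm^{25/2-2\gamma}$. Taking suprema over $m$ and $z$ as in \eqref{max}, we obtain
\begin{equation}\label{nearlylinear}
|\tilde Y_m|_{m,z}=O(m^{2-\gamma}),\qquad\sup_{c\in\Sigma_m}\|\tilde Y_m^0(c)-\sigma(c)Z_m(c)\|_{m,z}=O(m^{13-2\gamma}).
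\end{equation}
The same argument applies to $Z_m$ itself, on a fixed complex neighbourhood of $[-M,M]$. It shows that $\sup_{|c|\le M}\|Z_m(c)\|_{m,z}=O(m^{2-\gamma})$ for all $m\ge1$. With Lemma \ref{lem:kernel}, it also shows that the approximations of $v$ converge to $v$ locally uniformly in $(c,z)$, in probability.

\medskip\noindent\textbf{Step 7:} \textit{(Modelledness)}\quad Increase $n$ so that the data at scales $m\ge n$ agree with the stationary ones for $t>\tau/4$. We work on the good events. For $\tau/2\le t\le T$, the bounds \eqref{nfbounds} and \eqref{nearlylinear} give $|\zeta_m|+\ell_m|\nabla\zeta_m|=O(m^{2-\gamma})$, where $\zeta_m=\zeta_m(\phi_{m-1})$. Summing over scales,
\[
|u-\phi_m|=O(m^{3-\gamma}),\qquad\ell_m|\nabla\phi_m|=O(m^{2-\gamma}).
\]
In particular, the term of $\zeta_m$ that contains $\chi_m^1$ is $O(m^{8-2\gamma})$.

Let $\ell_{j+1}\le|z-z'|<\ell_j$, $k=\lfloor j/2\rfloor$ and $c=u(z)$. We may assume that $k\ge n$. By \eqref{scales} and \eqref{morrey}, the increments of $\phi_k$ and of $\sum_{m\le k}K_m^c*Z_m(c)$ between $z$ and $z'$ are $O(2^{-j/2})$.

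For $m>k$ and $y\in\{z,z'\}$, it follows that $|\phi_{m-1}(y)-c|=O(j^{3-\gamma})$. We also have $|\partial_c\chi_m^0|=O(m^{4-\gamma})$. Hence \eqref{nearlylinear} and Lemma \ref{lem:kernel} give
\[
\zeta_m(y)=\sigma(c)\big(K_m^c*Z_m(c)\big)(y)+O\big(m^{13-2\gamma}+m^{4-\gamma}j^{3-\gamma}\big).
\]
Since $u=\phi_k+\sum_{m>k}\zeta_m$, summing over $m>k$ gives the estimate in ii), with error $O(j^{14-2\gamma})$. The best constant in that estimate is lower semicontinuous under locally uniform convergence of $(u,v)$. It is bounded in probability along the approximation, so it is almost surely finite in the limit.
\end{proof}

\section{Proof of Corollary \ref{cor:gauss}: Mollified Gaussian noise}

\begin{proof}
\textbf{Step 1:} \textit{(Decomposition)}\quad Let $\cK_1=\cK\one_{|z|\ge\ell_3}$ and $\cK_n=\cK\one_{\ell_{n+2}\le|z|<\ell_{n+1}}$ for $n\ge2$. Put $\xi_n=\cK_n*W$. The periodisation of $\cK_n$ has $L^2$-norm at most $C\ell_n^{-2}n^{-14}$. Gaussian moments of order $q_n$ cost a factor $C\sqrt n$. So $(\xi_n)_n$ is a noise, with $\gamma=27/2$.

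For small $\varepsilon$ choose $N$ with $\ell_{N+2}<\varepsilon\le\ell_{N+1}$. Put
\[
\xi_n^\varepsilon=\rho_\varepsilon*\xi_n\quad(n<N),\qquad\xi^\varepsilon_N=\rho_\varepsilon*(\cK\one_{B_{\ell_{N+1}}})*W,\qquad\xi_n^\varepsilon=0\quad(n>N).
\]
This is a regular noise whose sum is $\rho_\varepsilon*\xi$. By Young's inequality, the kernel of $\xi_N^\varepsilon$ has $L^2$-norm at most
\[
C\ell_N^{-D_*/2}\,\ell_N^{D_*/2-2}N^{-13}.
\]
Hence scale $n$ contributes at most $Cn^{-1/2}$ to $\tn{\xi^\varepsilon-\xi}$, uniformly in $\varepsilon$. For fixed $n$, the periodisation of $\rho_\varepsilon*\cK_n$ converges in $L^2$ to that of $\cK_n$. So $\tn{\xi^\varepsilon-\xi}\to0$, and Theorem \ref{thm:main} applies with $h_\varepsilon=h^{\xi^\varepsilon}$.

\medskip\noindent\textbf{Step 2:} \textit{(The examples)}\quad In \eqref{examples} we have $D_*=4$. At frequencies of size $2^j$, a derivative of the multiplier of parabolic order $k\ge1$ is $O(2^{-jk}j^{-14})$. We decompose the Fourier transforms of $x_i\cK$ and $t\cK$ dyadically. For $|z|=r\le\frac12$ this gives
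\[
|\cK(z)|\le C\sum_{k=1,2}r^{-k}\sum_{j\ge1}2^{(4-k)j}j^{-14}(1+2^jr)^{-5}\le Cr^{-4}|\log r|^{-14}.
\]
The multiplier is a smooth symbol, so $\cK$ decays rapidly. The bound above is integrable and the multiplier tends to zero at infinity, so $\cK$ has no part supported at the origin.
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{lem:kernel} and \ref{lem:classical}: Classical estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
By scaling we take $n=0$. The kernels have compact support, so we may assume that $f\in L^p(\R^{1+d})$. Since $p>D$, both $K_0^c$ and $\nabla K_0^c$ lie in $L^{p'}$. This bounds $K_0^c*f$ and its gradient. Next, $L^c(K_0^c*f)=f-P_0^c*f$, and
\[
|i\omega+k\cdot a(c)k|\gtrsim|\omega|+|k|^2 .
\]
The Marcinkiewicz multiplier theorem therefore bounds the time derivative and the Hessian in $L^p$.

Let $\varsigma$ be the parabolic size of the frequency. The Fourier transform of $P_j^c$ is bounded by $1+C\ell_j\varsigma$ for $\ell_j\varsigma\le1$, and by $C_k(1+\ell_j\varsigma)^{-k}$ for every $k$. Hence $\prod_j\max(1,|\hat P_j^c|)\lesssim1$, and so $|\hat P^c_{0,m}|\lesssim|\hat P_1^c|$. It follows that $P^c_{0,m}$ and each of its derivatives is bounded uniformly in $m$. Its support lies in $B_1$, because $\sum_{j\ge1}\ell_j=1$.
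\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:classical}]
i) The difference $w=u-v$ satisfies $Lw\le\tilde k|w|$ with $0\le\tilde k\in L^p$. Here $L$ is a uniformly parabolic linear operator with continuous leading coefficients, a bounded drift and no zeroth-order term. Let $\omega\ge0$ solve $L\omega=\tilde kw_+$ with zero initial data. Then $L(w-\omega)\le0$ on $\{w>\omega\}$. The maximum principle for strong solutions \cite[Chapter VII]{Li} gives
\[
w\le\omega\le C\|\tilde k\|_{L^p}\sup w_+ .
\]
On a short time interval $C\|\tilde k\|_{L^p}<1$, so $w_+=0$ there. We then iterate.

ii) By scaling we take $j=0$. For $t<t_1$ we have
\[
|\partial_t\phi-a(\phi):\nabla^2\phi|\le C|\nabla\phi|^2+|\cN(\phi)| .
\]
Fix a backward cylinder and a large constant $k$. The functions $1-e^{-k(\phi-\inf\phi)}$ and $1-e^{-k(\sup\phi-\phi)}$ are non-negative supersolutions for $\partial_t-a(\phi):\nabla^2$, up to the error $k|\cN(\phi)|$. They are comparable to $\phi-\inf\phi$ and $\sup\phi-\phi$, with constants depending on $M$. The weak Harnack inequality of Krylov and Safonov \cite[Chapter VII]{Li} therefore gives decay of oscillation. So $\phi$ has a H\"older modulus of continuity that depends only on $M$.

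The interior $L^p$-estimate on backward cylinders \cite{Kr,Li} now gives
\[
\|\partial_t\phi\|_0+\|\nabla^2\phi\|_0\le C(M)\big(1+\big\||\nabla\phi|^2\big\|_0\big).
\]
On a spatial cube of side $r$, the Gagliardo--Nirenberg inequality reads
\[
\|\nabla\phi\|_{L^{2p}}^2\lesssim(\operatorname{osc}\phi)\,\|\nabla^2\phi\|_{L^p}+r^{d/p-2}(\operatorname{osc}\phi)^2 .
\]
For $r$ small depending on $M$, the oscillation is so small that the first term can be absorbed. Finally, \eqref{morrey} and $|\phi|\le M$ bound $\|\nabla\phi\|_\infty$.
\end{proof}

\end{document}
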